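\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\rn}{{\mathbb R^n}}
\newcommand{\cl}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{\bf Gaussian Estimates for Heat Kernels of Higher Order Schr\"odinger Operators: The Exact Range of Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $m,n\in\mathbb N$. We prove that the heat kernel of $(-\Delta)^m+V$ on $\rn$ satisfies a global Gaussian upper bound for every nonnegative locally integrable $V$ if and only if $m=1$, or $m=2$ and $n\le 8$, or $m\ge3$ and $n\le 2m+2$. The main case is $(m,n)=(2,8)$, where Maz'ya's weighted positivity fails and a weight adapted to the solution takes its place. This also settles the remaining case of Maz'ya's problem on Green functions in arbitrary domains. For a general homogeneous elliptic operator with real constant coefficients and $n>2m$, we obtain the global Gaussian bound for a class of subcritical potentials of either sign and of any size.
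\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

Let $P(D)$ be a homogeneous operator of order $2m$ on $\rn$ with real constant coefficients, whose symbol $P(\xi)$ is positive for $\xi\neq0$. Let $V$ be real and $\cl:=P(D)+V$. This article concerns the \emph{global Gaussian estimate}
\begin{equation}\label{GE}
|p_t(x,y)|\le \frac{C}{t^{n/(2m)}}\exp\left\{-c\frac{|x-y|^{2m/(2m-1)}}{t^{1/(2m-1)}}\right\},\qquad t>0,\ x,y\in\rn,
\end{equation}
for the kernel $p_t$ of $e^{-t\cl}$.

If $m=1$ and $0\le V\in L^1_\loc(\rn)$, then \eqref{GE} follows from the Feynman--Kac formula (see \cite{Si}). For $m\ge2$ the semigroup does not preserve positivity, and a nonnegative potential need not make the kernel smaller. Barbatis and Davies \cite{BD} proved \eqref{GE} for $V\geq 0$ when $n<2m$. In all dimensions, Deng, Ding and Yao \cite{DDY} obtained \eqref{GE} with an extra factor $e^{wt}$ for potentials of Kato type (see also \cite{Ba}). They left open whether one can take $w=0$, even for $V\ge0$. Cao, Liu, Yang and Zhang \cite[Theorem 1.1]{CLYZ} removed this factor under a smallness condition on $V$, imposed at all scales and expressed through generalized Schechter classes.

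There is a parallel problem for the Dirichlet Green function $G_\Omega$ of $(-\Delta)^m$, $n>2m\geq4$, on a bounded open set $\Omega$. Maz'ya \cite{M79,M99} proved that $|G_\Omega(x,y)|\le C|x-y|^{2m-n}$, with $C$ independent of $\Omega$, for $n\in\{2m+1,2m+2\}$ and for $(m,n)=(2,7)$. His method rests on the positivity of the operator with its fundamental solution as a weight, which fails for $\Delta^2$ when $n\ge8$. The other dimensions are the subject of \cite[Problems 32 and 33]{M18}. Recently Li \cite{Li} gave counterexamples for $m=2$, $n\ge9$ and for $m\ge3$, $n\ge2m+3$, leaving only $(m,n)=(2,8)$ undecided.

\medskip
\noindent{\bf Question.} When does \eqref{GE} hold with no restriction on the size of $V$?
\medskip

For $(-\Delta)^m$ and $V\geq0$ we give a complete answer. Call $(m,n)$ \emph{admissible} if
\[
m=1,\qquad\text{or}\qquad m=2\ \text{and}\ n\le8,\qquad\text{or}\qquad m\ge3\ \text{and}\ n\le2m+2.
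\]
For $n>2m$, let $F$ be the fundamental solution of $P(D)$ that is homogeneous of degree $2m-n$, and let $G_V$ be the Green operator of $\cl$ (see Section \ref{s2.1}).

\begin{theorem}\label{thm1}
Let $P(D)=(-\Delta)^m$.
\begin{itemize}
\item[\rm(a)] If $(m,n)$ is admissible, then \eqref{GE} holds for any $0\le V\in L^1_\loc(\rn)$, with $C$ and $c$ depending only on $m$ and $n$. If moreover $n>2m$, then
\begin{equation}\label{dom}
|G_Vh|\le F*|h|\qquad\text{for any } h\in L^\infty_{\rm c}(\rn).
\end{equation}
\item[\rm(b)] If $(m,n)$ is not admissible, then there exist $\epsilon>0$ and a smooth radial $V$ with $0\le V(x)\le C(1+|x|)^{-2m}$ such that
\[
\limsup_{t\to\infty}\,t^{\frac n{2m}-\epsilon}\,\|e^{-t\cl}\|_{L^1(\rn)\to L^\infty(\rn)}=\infty.
\]
\end{itemize}
\end{theorem}

The potential in (b) is bounded, hence in the Kato class. Thus, the factor $e^{wt}$ of \cite{DDY} cannot be dropped in general. The second theorem treats any $P(D)$ and potentials of either sign. Let
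\[
\|W\|_{\mathcal K}:=\sup_{x\in\rn}\int_\rn|F(x-y)||W(y)|\,dy.
\]

\begin{theorem}\label{thm2}
Let $n>2m$ and $V=V_0+W+U$, where $W$ and $U$ are real, $\|W\|_{\mathcal K}<1$, and $U\in L^\infty_{\rm c}(\rn)$. Assume that either $V_0=0$, or $P(D)=(-\Delta)^m$, $(m,n)$ is admissible and $0\le V_0\in L^1_\loc(\rn)$. Assume also that $\cl\ge\epsilon P(D)$ in the sense of forms for some $\epsilon>0$, which is automatic if $U\ge0$ or $V\ge0$. Then \eqref{GE} holds.
\end{theorem}

For example, for any $P(D)$, $n>2m$ and $a<-2m$, Theorem \ref{thm2} gives \eqref{GE} for $V=c(1+|x|)^a$ with every $c>0$, whereas \cite{CLYZ} requires $|c|$ to be small. By Theorem \ref{thm1}(b), the decay condition $|V|\le C(1+|x|)^a$ does not suffice when $a=-2m$. We do not determine which operators $P(D)\neq(-\Delta)^m$ allow arbitrary $V\geq0$. Nor do we extend the H\"older estimate stated in \cite[Theorem 1.1(b)]{CLYZ}, for the reason given in Remark \ref{holder}.

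Theorem \ref{thm1} also answers \cite[Problems 32 and 33]{M18} affirmatively in the case left open in \cite{Li}.

\begin{corollary}\label{cor}
For any bounded open set $\Omega\subset\rr^8$, the Dirichlet Green function of $\Delta^2$ satisfies
\[
|G_\Omega(x,y)|\le\frac1{16\pi^4|x-y|^4}.
\]
In particular, if $h\in L^p(\Omega)$ with $p>2$, then the solution $v\in W_0^{2,2}(\Omega)$ of $\Delta^2v=h$ is bounded.
\end{corollary}

The proof of Theorem \ref{thm1}(a) has three steps.
\begin{enumerate}
\item[(i)] The Kelvin transform reduces \eqref{dom} to a maximum principle for functions with $u(-\Delta)^mu\le0$.
\item[(ii)] We prove this principle for $n=2m+2$, where it is a form of Maz'ya's weighted positivity, and for $(m,n)=(2,8)$. In the latter case we multiply Maz'ya's weight $|x|^{-4}$ by a function of the spherical mean of $u$, chosen separately on each interval where that mean is monotone. This is the main new idea of the article.
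\item[(iii)] We pass from \eqref{dom} to \eqref{GE} by a local estimate and the exponential perturbation method of Davies \cite{Da}. Lower dimensions follow by descent.
\end{enumerate}
Part (b) adapts to potentials the mechanism that Li \cite{Li} found for domains: the potential of a sphere overshoots at its center, and the overshoot is amplified along lacunary scales.

Section \ref{s2} contains the preliminaries and step (i). Section \ref{s3} treats dimension eight. The main results are proved in Section \ref{s4}.

Throughout, $L^\infty_{\rm c}$ denotes the bounded functions with compact support, $r_+:=\max\{r,0\}$, and $C$ is a positive constant that may change between occurrences. Terminating decimals are exact numbers unless preceded by $\approx$.

\section{Higher order Schr\"odinger operators}\label{s2}

\subsection{Forms and Green operators}\label{s2.1}

Let $Q_0(f):=\int P(\xi)|\widehat f(\xi)|^2\,d\xi$ and $Q_V(f):=Q_0(f)+\int V|f|^2$, the latter on
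$\mathcal D_V:=\{f\in W^{m,2}(\rn):\ \int|V||f|^2<\infty\}$.
All our potentials are locally integrable and satisfy, for some $c_0>0$,
\begin{equation}\label{coer}
Q_V(f)\ge c_0\left[Q_0(f)+\int_\rn|V||f|^2\right],\qquad f\in\mathcal D_V.
\end{equation}
Then $Q_V$ is closed, and $\cl$ is the associated self-adjoint operator.

Let $n>2m$ and $\mathcal E_V:=\{f\in\dot W^{m,2}(\rn):\ \int|V||f|^2<\infty\}\subset L^{2n/(n-2m)}(\rn)$. This is a Hilbert space under $Q_V$, and $\mathcal D_V$ is dense in it by a cutoff argument and Hardy's inequality. For $h\in\mathcal E_V^*$, define $G_Vh\in\mathcal E_V$ by $Q_V(G_Vh,g)=\langle h,g\rangle$ for all $g\in\mathcal E_V$. For real $h\in L^\infty_{\rm c}$,
\begin{equation}\label{var}
\langle G_Vh,h\rangle=\sup\{2\langle h,g\rangle-Q_V(g):\ g\in\mathcal D_V\ \text{real}\}.
\end{equation}

\subsection{Reduction to a maximum principle}\label{s2.2}

In this subsection $P(D)=(-\Delta)^m$ and $n>2m$, so that $F(x)=c_{m,n}|x|^{2m-n}>0$. Consider the statement
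\begin{equation}\label{MP}
\text{if $\mu\in C_{\rm c}^\infty(\rn)$ is real, $u=1-F*\mu$, and $u\mu\ge0$, then $|u|\le1$.}
\end{equation}

\begin{lemma}\label{lem-kelvin}
If \eqref{MP} holds, then \eqref{dom} holds for any $0\le V\in L^1_\loc(\rn)$.
\end{lemma}

\begin{proof}
First let $0\le V\in C_{\rm c}^\infty(B)$ for a ball $B$. The operator $T_Vh:=V\cdot(F*h)$ is compact on $L^1(B)$. If $h+T_Vh=0$, then $h$ is bounded by iteration, and $0\le\langle h,F*h\rangle=-\int V|F*h|^2$, so $h=0$. Hence $I+T_V$ is invertible. With $F_y:=F(\cdot-y)$, the function
\begin{equation}\label{gy}
g_y:=F_y-F*(I+T_V)^{-1}(VF_y)
\end{equation}
solves $g_y=F_y-F*(Vg_y)$, and $G_Vh=\int g_y\,h(y)\,dy$.

Suppose that $V$ vanishes near $y$, and translate so that $y=0$. Let $x^*:=x/|x|^2$ and $u(x):=g_0(x^*)/F(x^*)$. Since $|x^*-\xi^*|=|x-\xi|/(|x||\xi|)$, a change of variables gives
\[
u=1-F*(V^*u),\qquad 0\le V^*(x):=|x|^{-4m}V(x^*)\in C_{\rm c}^\infty(\rn\setminus\{0\}).
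\]
Thus, \eqref{MP} yields $|g_y|\le F_y$. If $V$ does not vanish near $y$, multiply it by cutoff functions that vanish in shrinking neighborhoods of $y$. The corresponding $T_V$ converge in norm and $VF_y$ converge in $L^1$. So the functions \eqref{gy} converge in $L^1_\loc$, and again $|g_y|\le F_y$.

It remains to pass to limits. Let $0\le V_k\to V$ almost everywhere, with either $V_k\le V$, or $V_k$ uniformly bounded and supported in a fixed ball. The functions $v_k:=G_{V_k}h$ are bounded in $\dot W^{m,2}$, and $V_k^{1/2}v_k$ are bounded in $L^2$. Along a subsequence, $v_k\to v$ weakly and almost everywhere, and $V_k^{1/2}v_k\to V^{1/2}v$ weakly. Since $V_k^{1/2}g\to V^{1/2}g$ in $L^2$ for $g\in\mathcal E_V$, we get $v=G_Vh$. Mollification now gives \eqref{dom} for $0\le V\in L_{\rm c}^\infty$, and truncation gives it in general.
\end{proof}

The next lemma is a version of the bound $0<U<2$ for capacitary potentials in \cite{M02}. We include a short proof.

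\begin{lemma}\label{lem-mazya}
Statement \eqref{MP} holds when $n=2m+2$.
\end{lemma}

\begin{proof}
By translation it suffices to show that $A:=F*\mu(0)\in[0,2]$. Here $F=c|x|^{-2}$. Let $\nu:=|x|^{-2}\mu$, so that $A=c\int\nu$. From $\int Fu\mu\ge0$ and symmetrization,
\[
2A\ge c^2\iint\frac{|x|^2+|y|^2}{|x-y|^2}\nu(x)\nu(y)\,dx\,dy
=A^2+2c^2\sum_{j=1}^n\iint\frac{x_j\nu(x)\,y_j\nu(y)}{|x-y|^2}\,dx\,dy\ge A^2,
\]
because the Riesz kernel is positive definite.
\end{proof}

\section{The maximum principle in dimension eight}\label{s3}

\begin{proposition}\label{prop8}
Statement \eqref{MP} holds when $(m,n)=(2,8)$.
\end{proposition}

The proof has to be exact on a nonconstant function. Indeed, let $u=|x|^2-1$ for $|x|\le1$ and $u=1-2|x|^{-4}+|x|^{-6}$ for $|x|\ge1$. Then $\Delta^2u$ is a measure on the unit sphere, so that $u\Delta^2u=0$, and $u(0)=-u(\infty)$. The weight in Section \ref{s3.4} is modeled on this example.

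\subsection{A weighted inequality}\label{s3.1}

Suppose that $u$ is as in \eqref{MP} and $M:=\max|u|>1$. Move an extreme point of the convex hull of the compact set $\{|u|=M\}$ to the origin, and divide $u$ by $M$. Then
\[
u\Delta^2u\le0,\qquad |u|\le1,\qquad |u(0)|=1,\qquad u(\infty)=M^{-1},
\]
and no sphere centered at the origin is contained in $\{|u|=1\}$.

In this section, $t:=\log|x|^2$ and a prime denotes $d/dt$. Write $u=y(t)+z(t)$, where $y$ is the spherical mean and $z(t)\in L^2(S^7)$ has mean zero. The norm $|\cdot|$ and the product $\langle\cdot,\cdot\rangle$ refer to the normalized measure on $S^7$. Then
\begin{equation}\label{yz}
|y|<1,\qquad |z|^2\le1-y^2,\qquad |y(-\infty)|=1,\qquad y(+\infty)=M^{-1}.
\end{equation}
Moreover, $y'$, $z$ and their derivatives decay exponentially as $t\to\pm\infty$.

On spherical harmonics of degree $\ell$, the operator $|x|^4\Delta^2/16$ acts as
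\[
L_\kappa:=(\partial_t+1)^4-(2\kappa+5)(\partial_t+1)^2+(\kappa+2)^2,\qquad\kappa:=\ell(\ell+6)/4.
\]
In particular, $L_0y=y''''+4y'''+y''-6y'$, and $\kappa\ge7/4$ for $\ell\ge1$.

For a weight $\rho=e^{2\psi}$ depending on $t$, let $\phi:=\rho y$, $f:=e^\psi z$, $h:=\psi'^2-2\psi'$, and
\begin{align*}
\cR&:=\phi''y''+2(\phi''y'-\phi'y'')-\phi'y'+3(y^2-1)\rho',\\
\cZ&:=\left|f''+(2h+\tfrac12)f\right|^2+(\tfrac72-2h)|f'|^2
+\left[\tfrac{101}{16}-\tfrac{17}2h-3h^2-(h-2)_+^2-\psi''^2\right]|f|^2.
\end{align*}
Both quantities are multiplied by $c$ when $\rho$ is replaced by $c\rho$, and are unchanged when $u$ is replaced by $-u$.

\begin{lemma}\label{lem-weight}
Let $\psi\in W^{2,\infty}(\rr)$ have limits at $\pm\infty$. Then $\int_\rr(\cR+\cZ)\,dt<0$.
\end{lemma}

\begin{proof}
Integration by parts and \eqref{yz} give
\[
\int\rho\,yL_0y=3\rho(+\infty)(1-M^{-2})+\int\cR.
\]
Let $z_\ell$ be the component of $z$ of degree $\ell\geq1$. For the moment write $f=e^\psi z_\ell$ and $\beta:=1-\psi'$, so that $\beta^2=1+h$. Conjugation by $e^\psi$ turns $\partial_t+1$ into $\partial_t+\beta$, and
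\begin{align*}
\int\langle f,(\partial_t+\beta)^2f\rangle&=\int\left(\beta^2|f|^2-|f'|^2\right),\\
\int\langle f,(\partial_t+\beta)^4f\rangle&=\int\left(|f''+\beta^2f|^2-|2\beta f'+\beta'f|^2\right)\\
&=\int\left(|f''|^2+4\beta^2\langle f,f''\rangle-2\beta^2|f'|^2+(\beta^4-\beta'^2)|f|^2\right).
\end{align*}
Using $\int(\langle f,f''\rangle+|f'|^2)=0$, we find that $\int\rho\langle z_\ell,L_\kappa z_\ell\rangle$ equals
\[
\int\Big\{\left|f''+(2h+\tfrac12)f\right|^2+(2\kappa-2h)|f'|^2
+\left[\kappa^2+2\kappa-\tfrac14-(2\kappa+5)h-3h^2-\psi''^2\right]|f|^2\Big\}.
\]
If $\kappa=\frac74+e$ with $e\ge0$, then the bracket exceeds its value at $\kappa=\frac74$ by $e(e+\frac{11}2-2h)\ge-(h-2)_+^2$. Summing over $\ell$ and using $u\Delta^2u\le0$, we obtain
$0\ge3\rho(+\infty)(1-M^{-2})+\int(\cR+\cZ)$.
\end{proof}

We shall contradict Lemma \ref{lem-weight} by a suitable choice of $\rho$. The choice $\rho=1$ corresponds to Maz'ya's weight and gives
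\[
\cR=y''^2-y'^2,\qquad \cZ=\cZ_0:=|z''+\tfrac12z|^2+\tfrac72|z'|^2+\tfrac{101}{16}|z|^2.
\]

\subsection{Intervals of monotonicity}\label{s3.2}

Let $I=(t_1,t_2)$ be a component, possibly unbounded, of $\{y'\ne0\}$. When working on $I$, we may assume that $y'>0$ there. Let
\[
\delta:=\int_Iy'\le2,\qquad q:=\max_Iy',\qquad E:=\int_I(y'^2-y''^2).
\]
Since $y'$ vanishes at both ends of $I$, for any $\lambda\ge q$ we have
\[
E=\lambda\delta-\int_I\left[y''^2+y'(\lambda-y')\right]\le\lambda\delta-4\int_0^q\sqrt{v(\lambda-v)}\,dv.
\]
For $\lambda=q$ the last term is $\frac\pi2q^2$. For $\lambda=\frac43q$ it is $(\frac{16\pi}{27}+\frac{2\sqrt3}9)q^2>2.24q^2$. Therefore
\begin{equation}\label{loss}
E\le\frac{\delta^2}{2\pi},\qquad E\le\tfrac43q\delta-2.24q^2.
\end{equation}
The first bound is a form of the sharp one-dimensional Nash inequality. Rescaling $t$ in it gives
\begin{equation}\label{nash}
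\int_I(By'^2-Ay''^2)\le\frac{B^{3/2}}{A^{1/2}}\,\frac{\delta^2}{2\pi},\qquad A,B>0.
\end{equation}
We also use the elementary trace inequality
\begin{equation}\label{trace}
\int_I(A|v'|^2+B|v|^2)\ge\sqrt{AB}\,\tanh\big(\pi\sqrt{B/A}\big)\sup_I|v|^2\qquad\text{if }|I|\ge\pi.
\end{equation}

Call $I$ \emph{bad} if $\int_I\cZ_0<E$. On the other components, a constant weight already gives $\int_I(\cR+\cZ)\ge0$.

\begin{lemma}\label{lem-bad}
If $I$ is bad, then $|I|>\pi$, $q<0.6\delta\le1.2$, and, on $I$,
\[
|z|^2\le E/4.69,\qquad |z'|^2\le1.03.
\]
\end{lemma}

\begin{proof}
Since $E>0$, Wirtinger's inequality for $y'$ gives $|I|>\pi$, and \eqref{loss} gives $q<0.6\delta$. The bound on $z$ is \eqref{trace} with $A=\frac72$ and $B=\frac{101}{16}$. Finally, $\int_I|z'|^2\le\frac27E$ and $\int_I|z''|^2\le2E$. Hence
\[
|z'|^2\le\frac1\pi\int_I|z'|^2+2\|z'\|_{L^2(I)}\|z''\|_{L^2(I)}\le\left(\frac2{7\pi}+\frac4{\sqrt7}\right)\frac2\pi<1.03.\qedhere
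\]
\end{proof}

\subsection{Bad intervals without a zero}\label{s3.3}

\begin{lemma}\label{lem-nozero}
If $I$ is bad and $y$ has no zero in $I$, then $\rho:=1-y/4$ satisfies $\int_I(\cR+\cZ)\ge0$.
\end{lemma}

\begin{proof}
Here $\delta\le1$, $q\le0.6$, and
\[
\cR=(1-\tfrac y2)(y''^2-y'^2)-\tfrac12y'^2y''-y'^3+\tfrac34(1-y^2)y'.
\]
The second term integrates to zero. The integral of the last one is at least $\frac34(\delta^2-\frac13\delta^3)\ge\frac12\delta^2$. The remaining terms are at least $Ay''^2-By'^2$, where $(A,B)=(1,2.1)$ if $y<0$ and $(A,B)=(0.5,1.6)$ if $y>0$. In both cases $B^{3/2}A^{-1/2}<\pi$, so $\int_I\cR\ge0$ by \eqref{nash}.

Next, $\rho\ge\frac34$, $\psi'=-y'/(8\rho)\in[-0.1,0]$, and $\psi''=-y''/(8\rho)-2\psi'^2$. Thus $0\le h\le0.21$. Since $\int_Iy''^2\le\int_Iy'^2\le0.6$, we also have $\int_I\psi''^2<1$. Consequently $\cZ\ge3|f'|^2+(4-\psi''^2)|f|^2$, and $\int_I\cZ\ge0$ by \eqref{trace}.
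\end{proof}

\subsection{Bad intervals with a zero}\label{s3.4}

Let $I$ be bad and $y(t_0)=0$ for some $t_0\in I$. Let $g(s):=1+s-s^2$. We define $s=s(t)\in(0,1]$ and the weight by
\begin{equation}\label{rho}
\begin{aligned}
y&=s-1,&\rho&=g(s)&&\text{on }I_-:=(t_1,t_0],\\
y&=(1-s)g(s)=1-2s^2+s^3,\quad&\rho&=1/g(s)&&\text{on }I_+:=[t_0,t_2).
\end{aligned}
\end{equation}
At $y=0$ both branches have $\rho=1$ and $d\rho/dy=-1$. Also $y(t_2)<1$ by \eqref{yz}. Hence $\rho$ is a $C^{1,1}$ function of $y$ on $[y(t_1),y(t_2)]$.

\begin{lemma}\label{lem-zero}
The weight \eqref{rho} satisfies $\int_{I_\pm}(\cR+\cZ)\ge0$.
\end{lemma}

Let a dot denote $d/dt$ on $I_-$ and $-d/dt$ on $I_+$, and let $p:=\dot s>0$. On $I_\pm$, the variable $s$ runs from a value $s_\pm$ at the outer endpoint, where $p=0$, to $1$. Let
\begin{gather*}
a:=s(4-3s),\qquad b:=\frac{s-1/2}{g},\qquad b_1:=\frac{db}{ds}=\frac1g+2b^2,\qquad d:=p-s,\\
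\eta:=\dot p-p-\frac{pd}{4-3s},\qquad
\Gamma:=4-\frac{10}3s+\Big(\frac43-\frac s{4-3s}\Big)p>0,\qquad
T:=bp\Big(1+\frac d{4-3s}\Big)+b_1p^2.
\end{gather*}
Then $y'=p$ on $I_-$ and $y'=ap$ on $I_+$. On both halves,
\[
\psi'=-bp,\qquad h=2bp+b^2p^2,\qquad\psi''^2=(b\eta+T)^2.
\]
Since $\rho\le g\le\frac54$, Lemma \ref{lem-bad} and \eqref{loss} give
\begin{equation}\label{fsmall}
|f|^2\le\rho E/4.69\le\rho\,\delta^2/29.4,\qquad |f|^2\le0.17.
\end{equation}

We treat first the spherical mean and then the remaining harmonics.

\begin{lemma}\label{lem-radial}
If $f_\pm$ denotes the value of $f$ at the outer endpoint of $I_\pm$, then
\[
\int_{I_\pm}\cR\ge32s_\pm^3(1-s_\pm)|f_\pm|^2+\int_{I_\pm}(a\eta^2+\Gamma pd^2).
\]
\end{lemma}

\begin{proof}
We have $(y',\phi')=(p,ap)$ on $I_-$ and $(y',\phi')=(ap,p)$ on $I_+$. In both cases,
\begin{align*}
\cR-3(y^2-1)\rho'&=a\dot p^2+(4-6s)p^2\dot p+2(4-6s)p^3-ap^2\\
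&=\dot S+a\eta^2+\Gamma pd^2,
\end{align*}
where
\[
S:=(1-s)\left(\tfrac43p^3+4sp^2\right)-\tfrac43s^3+\tfrac56s^4.
\]
The second equality is checked by comparing the coefficients of the powers of $\dot p$ and $p$. Note that $S=-\frac12$ at $s=1$, whatever the value of $p$. With $s=s_\pm$, we have
\[
\int_{I_-}3(y^2-1)\rho'=\tfrac12+3s^2-5s^3+\tfrac32s^4,\qquad
\int_{I_+}3(y^2-1)\rho'=\tfrac72-3s+6s^2-5s^3+\tfrac32s^4-\frac3{g(s)}.
\]
Therefore $\int_{I_\pm}\cR=\Sigma_\pm(s_\pm)+\int_{I_\pm}(a\eta^2+\Gamma pd^2)$, where
\[
\Sigma_-(s):=\frac{s^2(1-s)(9-2s)}3,\qquad\Sigma_+(s):=\frac{s^3(1-s)(16-11s+2s^2)}{3g(s)}.
\]
By \eqref{fsmall}, $32|f|^2\le1.09\rho\delta^2$. Also $\delta\le2-s_-$ and $\delta\le2-s_+^2$. It thus suffices to note that, on $[0,1]$,
\[
1.09\,s\,g(s)(2-s)^2\le1.09\cdot\tfrac54\cdot\tfrac{32}{27}<\tfrac73\le\tfrac13(9-2s)
\]
and
\[
3.27(2-s^2)^2\le3.27(4-3s^2)\le16-11s+2s^2.
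\]
The last inequality holds because $2.92-11s+11.81s^2$ has negative discriminant.
\end{proof}

We now define an auxiliary Lipschitz function $w\geq0$ on $[0,1]$. Let $\nu$ be the continuous function on $[\frac12,1]$ that is affine between consecutive nodes of the following table, and let
\[
w(s):=\tfrac{15}2\left(s-\tfrac14\right)_+\ \text{ on }[0,\tfrac12],\qquad w(s):=\int_s^1\nu\ \text{ on }[\tfrac12,1].
\]
\[
\begin{array}{c|cccccc}
s&0.5&0.6&0.7&0.8&0.9&1\\\hline
\nu&-6.5&-3&0.5&4.5&10&20\\
w&1.875&2.35&2.475&2.225&1.5&0\\
b&0&5/62&20/121&15/58&40/109&1/2
\end{array}
\]
Let $\overline w$ be the piecewise affine interpolant of $w+\frac18$ at these nodes. Since $0\le d\nu/ds\le100$, we have $w\le\overline w$ on $[\frac12,1]$. Moreover,
\begin{equation}\label{wbound}
w(s)\le32s^3(1-s)\qquad\text{on }[0,1].
\end{equation}
Indeed, on $[0,\frac12]$ the right side is convex, and its tangent at $\frac12$ is $8(s-\frac14)$. On $[\frac12,0.9]$ it is concave and dominates $\overline w$ at the nodes. On $[0.9,1]$ we have $w\le20(1-s)$.

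\begin{lemma}\label{lem-point}
Almost everywhere on $I_\pm$, we have
$\cZ+a\eta^2+\Gamma pd^2\ge\big(w(s)|f|^2\big)^{\textstyle\cdot}$.
\end{lemma}

\begin{proof}
We discard the first square in $\cZ$ and use two consequences of the Cauchy--Schwarz inequality. If $\frac72-2h>0$, then
\begin{equation}\label{cs1}
(\tfrac72-2h)|f'|^2\ge\big(w|f|^2\big)^{\textstyle\cdot}-\Big[p\frac{dw}{ds}+\frac{w^2}{7/2-2h}\Big]|f|^2.
\end{equation}
If $\theta:=b^2|f|^2/a<1$, then
\begin{equation}\label{cs2}
\psi''^2|f|^2\le a\eta^2+(1-\theta)^{-1}T^2|f|^2.
\end{equation}

\emph{Case 1: $\frac12\le s\le1$.} Here $a\ge1$ and $0\le b\le\frac12$. Thus $p\le q\le1.2$, $0\le h\le1.56$, and $(1-\theta)^{-1}\le1.05$. Also $0\le1+d/(4-3s)\le\frac43$. By \eqref{cs1} and \eqref{cs2}, it suffices to prove that
\begin{equation}\label{goal1}
H(s,p)|f|^2\le\Gamma pd^2,
\end{equation}
where, with $h=2bp+b^2p^2$,
\[
H(s,p):=\tfrac{17}2h+3h^2+1.05\,p^2\left(\tfrac43b+b_1p\right)^2+\frac{\overline w^2}{7/2-2h}-\tfrac{101}{16}-p\nu.
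\]
Evaluating this rational expression at the nodes and rounding upward gives
\[
\begin{array}{c|cccccc}
s&0.5&0.6&0.7&0.8&0.9&1\\\hline
H(s,s+0.2)\le&-0.45&-0.44&-0.50&-0.56&-0.45&-0.51\\
H(s,1.2)\le&4.03&2.92&2.41&2.19&1.78&-0.51
\end{array}
\]
The functions $b$ and $b_1$ are nonnegative, increasing and convex on $[\frac12,1]$. Hence $H+p\nu$ is convex in $s$ between consecutive nodes, both along $p=1.2$ and along $p=s+0.2$. Between consecutive nodes, $\nu$ is affine and $(s+0.2)\nu(s)$ lies below its chord by at most $\frac14$. Therefore, for all $s\in[\frac12,1]$,
\[
H(s,s+0.2)<0,\qquad H(s,1.2)\le4.1.
\]
Also $H(s,0)<0$, since $\overline w\le2.6$. As $H$ is convex in $p\in[0,1.2]$, we obtain $H\le0$, and so \eqref{goal1}, whenever $d\le0.2$.

Let $d>0.2$ and $v:=1-s>0$. Convexity in $p$ gives $H\le4.1(d-0.2)/v$. Since $0.6\le p\le q$, \eqref{loss} gives $E\le2.24\,q(1.2-q)\le2.24\,p(1.2-p)$. So, by \eqref{fsmall}, $|f|^2\le0.6\,p\,(v+0.2-d)$. We use the inequality $(d-A)(B-d)\le\frac{(B-A)^2}{4AB}d^2$ with $A=0.2$ and $B=v+0.2$ to get
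\[
H|f|^2\le\frac{3.075\,v}{v+0.2}\,pd^2\le(1+3v)\,pd^2\le\Gamma pd^2.
\]
The second step holds because $3v^2-1.475v+0.2>0$. The third holds because $\Gamma\ge4-\frac{10}3s+\frac13p\geq4-3s$. This proves \eqref{goal1}.

\smallskip
In the remaining cases $s\le\frac12$, so that $-\frac12\le b\le0$, $0.8\le b_1\le1.5$, and $\psi'\ge0$. Since $0\le1+d/(4-3s)\le1+0.4p$, we have $T\le b_1p^2$ and $-T\le0.5p-0.6p^2\le\frac19$. Thus
\[
T^2\le b_1^2p^4+\tfrac1{81}.
\]
If $\psi'\le2$, then $-1\le h\le0$, and so $-\frac{17}2h-3h^2\ge0$.

\smallskip
\emph{Case 2: $\frac14\le s\le\frac12$.} Here $a\ge\frac{13}{16}$, $|b|\le\frac4{19}$, $b_1\le\frac{336}{361}$ and $p<1.5$. Hence $\psi'\le2$ and $(1-\theta)^{-1}T^2\le0.9p^4+0.02$. Also $w^2/(\frac72-2h)\le1.005$. By \eqref{cs1}, \eqref{cs2} and $|f|^2\le0.17$, it suffices to show that
\[
7.5p+0.9p^4\le5.28+5.88\,\Gamma pd^2.
\]
This is clear for $p\le\frac12$. For $p=\frac12+e$ with $e>0$, we have $d\ge e$ and $\Gamma\ge2.9+e$. The right side minus the left side is then at least
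\[
1.4-8e+7e^2+18e^3\ge1.4-9.125e+16e^2>0,
\]
where we used $e(e-\frac14)^2\ge0$.

\smallskip
\emph{Case 3: $s<\frac14$.} Here $w=0$. By \eqref{yz}, $|f|^2\le g(1-y^2)\le2sg$, and $b^2g\le\frac14$. So $\theta\le\frac2{13}$ and $(1-\theta)^{-1}T^2\le2.7p^4+0.02$. Moreover $\Gamma\ge\frac54p$, and hence $\Gamma pd^2\ge0.7p^4$ when $p\ge1$.

If $\psi'\le2$, it suffices by \eqref{cs2} to show that $(2.7p^4-6)|f|^2\le\Gamma pd^2$. This is clear for $p\le1$, and follows from $|f|^2\le0.17$ for $p\ge1$.

If $\psi'>2$, then $p>4$ and $0<h\le\psi'^2\le p^2/4$. By Lemma \ref{lem-bad},
\[
|f'|^2\le2\rho|z'|^2+2\psi'^2|f|^2\le2.6+0.085p^2.
\]
Therefore
\[
-\cZ-a\eta^2\le2h|f'|^2+\left(\tfrac{17}2h+4h^2+2.7p^4\right)|f|^2\le1.67p^2+0.55p^4\le0.7p^4\le\Gamma pd^2.
\]
This finishes the proof of Lemma \ref{lem-point}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-zero}]
Since $w(1)=0$, Lemmas \ref{lem-radial} and \ref{lem-point} and \eqref{wbound} give
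\[
\int_{I_\pm}(\cR+\cZ)\ge\left[32s_\pm^3(1-s_\pm)-w(s_\pm)\right]|f_\pm|^2\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop8}]
Bad intervals have length greater than $\pi$, so they form a locally finite family. On each of them, let $\rho$ be a constant multiple of the weight of Lemma \ref{lem-nozero} or Lemma \ref{lem-zero}. Between them let $\rho$ be constant, and choose the constants so that $\rho$ is continuous. Since $y'=0$ at the endpoints of bad intervals, $\rho\in C^{1,1}_\loc(\rr)$.

By \eqref{yz}, only finitely many bad intervals contain a zero of $y$. Hence $|\psi'|\le C|y'|$ and $|\psi''|\le C(|y''|+y'^2)$ on $\rr$, and $\psi$ satisfies the assumptions of Lemma \ref{lem-weight}. The integral of $\cR+\cZ$ over each component of $\{y'\ne0\}$ is nonnegative. Almost everywhere on $\{y'=0\}$ we have $\cR+\cZ=\rho(y''^2+\cZ_0)\ge0$. This contradicts Lemma \ref{lem-weight}, and so $M\le1$.
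\end{proof}

\section{Estimates for heat kernels}\label{s4}

\subsection{From Green operators to Gaussian estimates}\label{s4.1}

Let $\mathcal Ih:=|\cdot|^{2m-n}*h$.

\begin{proposition}\label{prop-G}
Let $n>2m$. Assume \eqref{coer} and that $|G_Vh|\le A\,\mathcal I|h|$ for any $h\in L_{\rm c}^\infty$. Then \eqref{GE} holds, with constants depending only on $P(D)$, $n$, $c_0$ and $A$.
\end{proposition}

\begin{proof}
We first recall the Caccioppoli inequality. Let $O'\Subset O$ be concentric balls or annuli, and let $v\in\mathcal E_V$ solve $\cl v=g$ weakly in $O$. Then
\begin{equation}\label{cacc}
\|v\|_{W^{m,2}(O')}\le C\left(\|v\|_{L^2(O)}+\|g\|_{L^2(O)}\right).
\end{equation}
To see this, test with $\zeta^{2m}v$ for a cutoff function $\zeta$. The potential cancels in $Q_V(\zeta^mv)-Q_V(v,\zeta^{2m}v)$. The remaining terms are absorbed by \eqref{coer} and the interpolation inequality
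$\|\zeta^j\nabla^jv\|_2\le\epsilon\|\zeta^m\nabla^mv\|_2+C_\epsilon\|v\|_{L^2(O)}$, $j<m$.

Let $u\in\operatorname{dom}(\cl)$ and let $B$ be a ball with radius in $[1,5^n]$. Let $h\in L^\infty$ be supported in $B$ and $v:=G_Vh$. Choose $\zeta\in C_{\rm c}^\infty(4B)$ with $0\le\zeta\le1$ and $\zeta=1$ on $3B$. Then
\[
\langle u,h\rangle=Q_V(\zeta u,v)=\langle\cl u,\zeta v\rangle+\left[Q_0(\zeta u,v)-Q_0(u,\zeta v)\right].
\]
The bracket is bounded by $C\|u\|_{W^{m,2}(4B)}\|v\|_{W^{m,2}(4B\setminus3B)}$. On $5B\setminus2B$ we have $\cl v=0$ and $|v|\le C\|h\|_1$. So \eqref{cacc} and duality give, almost everywhere on $B$,
\[
|u|\le A\,\mathcal I(\mathbf 1_{4B}|\cl u|)+C\left(\|u\|_{L^2(5B)}+\|\cl u\|_{L^2(5B)}\right).
\]
By Young's inequality, $\|u\|_{L^q(B)}\le C(\|\cl u\|_{L^p(5B)}+\|u\|_{L^2(5B)})$ whenever $p\ge2$ and $\frac1p-\frac1q=\frac1{2n}$. After $n$ iterations we obtain, for $u\in\operatorname{dom}(\cl^n)$,
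\begin{equation}\label{local}
\|u\|_{L^\infty(B(x,1))}\le C\sum_{k=0}^n\|\cl^ku\|_{L^2(B(x,5^n))}.
\end{equation}

We now follow Davies \cite{Da}. Let $\lambda\ge0$, and let $\varphi$ be real, smooth and bounded, with $|\nabla^j\varphi|\le1$ for $1\le j\le m$. The potential cancels again, so Leibniz' rule, interpolation and \eqref{coer} give
\[
\left|Q_V(e^{-\lambda\varphi}g,e^{\lambda\varphi}g)-Q_V(g)\right|\le\tfrac12Q_V(g)+C(1+\lambda^{2m})\|g\|_2^2.
\]
Thus $e^{\lambda\varphi}\cl e^{-\lambda\varphi}+C(1+\lambda^{2m})$ is $m$-sectorial with a fixed angle less than $\pi/2$. Hence
$\|e^{\lambda\varphi}\cl^ke^{-\cl/2}e^{-\lambda\varphi}\|_{2\to2}\le Ce^{C\lambda^{2m}}$ for $k\le n$. By \eqref{local},
\[
\|e^{\lambda\varphi}e^{-\cl/2}e^{-\lambda\varphi}\|_{2\to\infty}\le Ce^{C\lambda^{2m}}.
\]
The same holds for $-\varphi$. By duality and composition, $e^{-\cl}$ has a kernel with
$|p_1(x,y)|\le Ce^{C\lambda^{2m}-\lambda[\varphi(x)-\varphi(y)]}$.
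For $|x-y|\ge1$ we can choose $\varphi$ with $\varphi(x)-\varphi(y)\ge c|x-y|$. Optimizing in $\lambda$ gives \eqref{GE} for $t=1$. The assumptions are invariant under $V\mapsto r^{2m}V(r\,\cdot)$, so \eqref{GE} follows for all $t$.
\end{proof}

\subsection{Nonnegative potentials in admissible dimensions}\label{s4.2}

\begin{proof}[Proof of Theorem \ref{thm1}(a)]
The case $m=1$ is classical. For $(m,n)=(2,8)$ and for $n=2m+2$, the assertions follow from Proposition \ref{prop8}, Lemmas \ref{lem-mazya} and \ref{lem-kelvin}, and Proposition \ref{prop-G}. It remains to descend from dimension $n+1$ to dimension $n$.

Given $V\ge0$ on $\rn$, regard it as a function on $\rr^{n+1}$ that does not depend on the last variable. The Fourier transform in that variable decomposes the resulting operator into the operators $\cl_r:=(r^2-\Delta)^m+V$, $r\in\rr$. Their forms have the common domain $\mathcal D_V$ and decrease to $Q_V$ as $|r|\downarrow0$. So $e^{-t\cl_r}\to e^{-t\cl}$ strongly. If $n>2m$, then \eqref{var} and polarization also give $\langle\cl_r^{-1}h_1,h_2\rangle\to\langle G_Vh_1,h_2\rangle$ for $h_1,h_2\in L_{\rm c}^\infty$.

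Test the estimates in $\rr^{n+1}$ against $h_1\otimes\chi_R$ and $h_2\otimes\chi_R$, where $\chi_R:=R^{-1/2}\mathbf 1_{[0,R]}$, and let $R\to\infty$. The probability densities $|\widehat{\chi_R}|^2$ concentrate at $0$, and the autocorrelation of $\chi_R$ is at most $1$. Hence $e^{-t\cl}$ and $G_V$ are dominated by the integrals, in the last variable, of the corresponding majorants in $\rr^{n+1}$. The first integral is bounded by the right side of \eqref{GE} with new constants. The second is exactly the fundamental solution in $\rn$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $F(x)=(16\pi^4)^{-1}|x|^{-4}$. Let $h\in L^\infty_{\rm c}(\Omega)$. If $\Omega$ is smooth, let $V_k:=k\mathbf 1_{\rr^8\setminus\Omega}$. The functions $G_{V_k}h$ are bounded in $\dot W^{2,2}$. Any weak limit $v$ of them vanishes outside $\Omega$, hence lies in $W_0^{2,2}(\Omega)$, and it solves $\Delta^2v=h$ in $\Omega$. By \eqref{dom}, $|v|\le F*|h|$. For general $\Omega$, exhaust it by smooth open sets $\Omega_j$. The solutions on $\Omega_j$ are the orthogonal projections of the solution on $\Omega$ onto $W_0^{2,2}(\Omega_j)$, so they converge to it. This proves the bound on $G_\Omega$. The last assertion follows from H\"older's inequality.
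\end{proof}

\subsection{Potentials of either sign}\label{s4.3}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\theta:=\|W\|_{\mathcal K}<1$. Schur's test for the kernel $|W(x)|^{1/2}F(x-y)|W(y)|^{1/2}$, with test function $|W|^{1/2}$, gives $\int|W||g|^2\le\theta Q_0(g)$. Likewise $\int|U||g|^2\le CQ_0(g)$. Together with $Q_V\ge\epsilon Q_0$, this yields \eqref{coer}. By Proposition \ref{prop-G}, it suffices to prove that $|G_Vh|\le C\,\mathcal I|h|$.

We know that $|G_{V_0}h|\le|F|*|h|$, trivially if $V_0=0$ and by Theorem \ref{thm1}(a) otherwise. By truncation this extends to $h=Wg$ with $g\in\mathcal E_{V_0}$. The operator $G_{V_0}W$ has norm at most $\theta$ on $\mathcal E_{V_0}$, so
\[
G:=G_{V_0+W}=\sum_{k=0}^\infty(-G_{V_0}W)^kG_{V_0}.
\]
The $k$th term is dominated by the kernel
\[
\int|F(x-x_1)||W(x_1)||F(x_1-x_2)|\cdots|W(x_k)||F(x_k-y)|\,dx_1\cdots dx_k.
\]
One of the $k+1$ steps from $x$ to $y$ has length at least $|x-y|/(k+1)$. Bound the corresponding factor pointwise, and integrate the others, working outward from that step. This gives the bound $C(k+1)^{n-2m+1}\theta^k|x-y|^{2m-n}$. Hence $|Gh|\le C\,\mathcal I|h|$.

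Finally, let $N:=n+1$. The resolvent identity gives
\[
G_V=\sum_{k=0}^{2N-1}(-GU)^kG+(GU)^NG_V(UG)^N.
\]
Each term of the sum is dominated by $C\mathcal I$, by the argument just given. Let $B$ be a ball containing $\supp U$. Repeated use of Young's inequality on $B$ shows that
\[
\|(UG)^Nh\|_2\le C\int(1+|y|)^{2m-n}|h(y)|\,dy,\qquad|(GU)^Ng(x)|\le C(1+|x|)^{2m-n}\|g\|_{L^2(B)}.
\]
Since $\mathbf 1_BG_V\mathbf 1_B$ is bounded on $L^2$ and $|x-y|\le(1+|x|)(1+|y|)$, the last term is dominated by $C\mathcal I$ as well.
\end{proof}

\begin{remark}\label{holder}
Let $P(D)=(-\Delta)^m$, $n>2m$, and $0\le V\in C_{\rm c}^\infty(\rn)$ with $V\not\equiv0$. Then \eqref{GE} holds by Theorem \ref{thm2}. However, there is no $\gamma>0$ such that $|p_t(x,y)-p_t(x',y)|$ is bounded, for all $t>|x-x'|^{2m}$, by $(|x-x'|/t^{1/(2m)})^\gamma$ times the right side of \eqref{GE}. Otherwise, integration in $t$ would give $g_y(x)-g_y(x')=o(F(y))$ as $|y|\to\infty$, locally uniformly in $x$ and $x'$. By \eqref{gy}, $g_y/F(y)$ converges in $L^1_\loc$ to a solution of $u=1-F*(Vu)$. This solution would be constant, hence equal to $1$, forcing $V=0$.
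\end{remark}

\subsection{Failure in the other dimensions}\label{s4.4}

\begin{proof}[Proof of Theorem \ref{thm1}(b)]
Let $\sigma$ be the normalized measure on the unit sphere. Since $m\geq2$, the function $F*\sigma$ is continuous. For $|e|=1$, a beta integral gives (compare \cite[Section 2.3]{Li})
\[
A:=\frac{F*\sigma(0)}{F*\sigma(e)}=\frac{\Gamma(m)\Gamma(n/2+m-1)}{\Gamma(n/2)\Gamma(2m-1)}=\prod_{j=0}^{m-2}\frac{n/2+j}{m+j},
\]
where $\Gamma$ now denotes the gamma function. This quantity increases with $n$. For $m=2$ it equals $n/4$. For $m\ge3$ and $n=2m+3$,
\[
A=\frac{2m-1}m\prod_{k=m}^{2m-2}\Big(1+\frac1{2k+2}\Big)>\frac{2m-1}m\Big(1+\frac{m-1}{4m-2}\Big)=\frac{5m-3}{2m}\ge2.
\]
So $A>2$ for any pair that is not admissible. By mollifying a multiple of $\sigma$, we find a radial $0\le\mu\in C_{\rm c}^\infty(\{\frac12<|x|<2\})$ such that $\Phi:=F*\mu$ satisfies $\Phi(0)>2$ and $\Phi<1$ on $\supp\mu$.

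Let $\gamma:=1-\Phi(0)<-1$. For large $R>4|\gamma|$, let
\[
u(x):=-\sum_{j=0}^\infty\gamma^{-j}\Phi(x/R^j),\qquad\delta:=\frac{\log|\gamma|}{\log R}\in(0,1).
\]
Then $u$ is smooth, $u(0)=\gamma\ne0$, and $|\nabla^ku(x)|\le C_k(1+|x|)^{-\delta-k}$ for all $k$. Since $-\Phi(0)\sum_{i\ge1}\gamma^{-i}=1$, we have, uniformly in $j\geq0$ and $\xi\in\supp\mu$,
\[
\gamma^ju(R^j\xi)=-\Phi(\xi)-\sum_{i=1}^\infty\gamma^{-i}\Phi(\xi/R^i)-\sum_{i=1}^j\gamma^i\Phi(R^i\xi)=1-\Phi(\xi)+O(R^{-1}).
\]
Fix $R$ so large that this is bounded below by a positive constant, and define
\[
V(x):=\sum_{j=0}^\infty\frac{R^{-2mj}\mu(x/R^j)}{\gamma^ju(x)}\ge0.
\]
Then $V$ is smooth and radial, $|\nabla^kV(x)|\le C_k(1+|x|)^{-2m-k}$, and $(-\Delta)^mu+Vu=0$.

Let $\zeta\in C_{\rm c}^\infty(B(0,2))$ equal $1$ on $B(0,1)$, and let $u_r:=\zeta(\cdot/r)u$ for $r\geq1$. The function $\cl u_r$ is supported in $\{r\le|x|\le2r\}$, and the bounds on $u$ and $V$ give
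\[
\|(1+r^{2m}\cl)^nu_r\|_2\le Cr^{n/2-\delta}.
\]
Suppose that the conclusion fails for $\epsilon:=\delta/(2m)$. Then any $g\in C_{\rm c}^\infty(\rn)$ satisfies $\|e^{-t\cl}g\|_2\le C_g(1+t)^{-(n-\delta)/(4m)}$. Hence
\[
\|(1+r^{2m}\cl)^{-n}g\|_2\le C\int_0^\infty s^{n-1}e^{-s}\|e^{-sr^{2m}\cl}g\|_2\,ds\le C_gr^{-(n-\delta)/2}.
\]
For large $r$ it follows that $|\langle g,u\rangle|=|\langle g,u_r\rangle|\le C_gr^{-\delta/2}$. Letting $r\to\infty$ gives $u=0$, which contradicts $u(0)\neq0$. This finishes the proof of Theorem \ref{thm1}.
\end{proof}

\end{document}
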